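\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\op}{\operatorname}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Spectral uniqueness]{Spectral uniqueness of bi-invariant metrics on orthogonal and special unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
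We show that a bi-invariant metric shares its Laplace spectrum with no other left-invariant metric on $\mathrm{SO}(n)$ for $n\geq9$, on $\mathrm{Spin}(n)$ for $n\geq17$, on $\mathrm{SU}(3)$, and on $\mathrm{SU}(n)$ for all large $n$.
Together with Lauret's theorem for $\mathrm{Sp}(n)$, this gives spectral uniqueness on all but finitely many simply connected compact simple Lie groups.
The proof studies how products of first eigenfunctions are distributed over the spectrum.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two closed Riemannian manifolds are \emph{isospectral} when their Laplace--Beltrami operators have the same eigenvalues with the same multiplicities.
Isospectral manifolds need not be isometric, even when they are homogeneous: Schueth~\cite{Schueth} and Proctor~\cite{Proctor} found continuous isospectral families of left-invariant metrics on classical compact Lie groups.
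Symmetric metrics are expected to be more rigid, and Gordon, Schueth and Sutton~\cite[Rem.~3.2]{GSS} conjectured that the following question has an affirmative answer.

\begin{question}\label{question}
Let $g_0$ be a bi-invariant metric on a compact connected simple Lie group. Is $g_0$ the only left-invariant metric with its spectrum?
\end{question}

Locally, the answer is known.
Schueth~\cite{Schueth} ruled out isospectral deformations of $g_0$ through left-invariant metrics, and it is shown in \cite{GSS} that $g_0$ is spectrally isolated among them.
Globally, the groups $\SU(2)$ and $\SO(3)$ are covered by the work of Tanno~\cite{Tanno} and of Lin, Schmidt and Sutton~\cite{LSS} (see also \cite{Lauret3}), and Lauret~\cite{LauretSp} settled $\Sp(n)$ for every $n$.
Later work deals with symmetric spaces that are not of group type \cite{BLP,LR}.
To our knowledge, Question~\ref{question} has remained open for every other simple group, starting with $\SU(3)$.

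Our main result is the following.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ with the following property. Let $G$ be one of the groups
\begin{enumerate}
\item $\SO(n)$ with $n\geq9$, or $\Spin(n)$ with $n\geq17$;
\item $\SU(3)$, or $\SU(n)$ with $n\geq n_0$.
\end{enumerate}
If a left-invariant metric $g$ on $G$ is isospectral to a bi-invariant metric $g_0$, then $g=g_0$.
\end{theorem}

Combining this with \cite{LauretSp} and the classification of simple Lie algebras, we obtain:

\begin{corollary}
Question~\ref{question} has an affirmative answer for all but finitely many simply connected compact simple Lie groups.
\end{corollary}

We start as Lauret does.
The multiplicity of the first eigenvalue is a sum of dimensions of irreducible representations, and a trace inequality from \cite{GSS} shows that the obvious way of writing this sum forces $g=g_0$.
As noted at the end of \cite{LauretSp}, for the other groups there are further ways of writing it.
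We exclude them by forming tensor products of first eigenvectors.
These products force the next eigenvalues to occur in certain large representations, for which the multiplicities leave no room.
Expanding products of eigenfunctions and using positivity is also the idea behind the bootstrap bounds of Bonifacio and Hinterbichler~\cite{BH}.
For $\SU(n)$ we need in addition all powers of the reproducing kernel of the first eigenspace, which we control by a central limit theorem.
In case (1) and for $\SU(3)$, only the volume and the bottom of the spectrum are used (Theorems~\ref{thm:SO} and~\ref{thm:SU3}).

\section{Spectra of left-invariant metrics}\label{sec:prelim}

Let $G$ be a compact connected simple Lie group, $g_0$ a bi-invariant metric, and $g$ a left-invariant metric.
Fix a $g$-orthonormal basis $\{Y_i\}$ of the Lie algebra.
Representations are finite-dimensional and carry $G$-invariant inner products, and Haar measure has total mass one.

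The element $\Delta=-\sum_iY_i^2$ acts on each representation $U$ as a non-negative self-adjoint operator whose kernel consists of the invariant vectors.
It commutes with equivariant maps.
We write $U(\nu)$ for its $\nu$-eigenspace and $d_U=\dim U$.
The conjugate representation satisfies $\overline U(\nu)=\overline{U(\nu)}$.
The Laplace--Beltrami operator of $g$ sends the function $x\mapsto\ip{x\xi}{\eta}$ to $x\mapsto\ip{x\Delta\xi}{\eta}$ (see \cite[\S2]{LauretSp}).
By the Peter--Weyl Theorem, the multiplicity of $\nu$ in the spectrum of $g$ is therefore
\begin{equation}\label{eq:mult}
m(\nu)=\sum_{U\in\widehat G}d_U\dim U(\nu).
\end{equation}

For the metric $g_0$, the operator $\Delta$ acts on the irreducible representation $U$ of highest weight $\omega$ as the Casimir eigenvalue $\lambda^U=\ip{\omega}{\omega+2\rho}$.
This number is superadditive in $\omega$.
By Weyl's formula, $d_U$ does not decrease when a dominant weight is added to $\omega$.

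\begin{theorem}[{Gordon, Schueth, Sutton \cite[Prop.~3.1]{GSS}}]\label{thm:GSS}
If $g\neq g_0$ and $\vol(g)\leq\vol(g_0)$, then $\tr(\Delta|_U)>d_U\lambda^U$ for every non-trivial $U\in\widehat G$. In particular, $U(\lambda^U)\neq U$.
\end{theorem}

For $\xi\in U$, let $\mu_\xi$ be the measure whose mass at $\nu$ is the squared norm of the projection of $\xi$ to $U(\nu)$.
It is supported on the spectrum of $g$, and it is the sum of the measures of the components of $\xi$ in any orthogonal invariant decomposition of $U$.
If $u,v$ are unit eigenvectors with eigenvalue $\lambda$, in possibly different representations, then the mean of $\mu_{u\otimes v}$ is
\begin{equation}\label{eq:mean}
\ip{\Delta(u\otimes v)}{u\otimes v}=2\lambda-2\sum_i\ip{Y_iu}{u}\ip{Y_iv}{v}.
\end{equation}
The numbers $\ip{Y_iv}{v}$ are purely imaginary.
Hence they vanish for real vectors in real representations, and in general $\frac12(\mu_{u\otimes v}+\mu_{u\otimes\bar v})$ has mean exactly $2\lambda$.

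We will also use an inequality of Stroock--Varopoulos type.

\begin{lemma}\label{lem:SV}
Let $G$ act on $\op{End}(U)$ by conjugation, with the Hilbert--Schmidt inner product. If $h\in\op{End}(U)$ is Hermitian and $\Delta h=\lambda h$, then $\ip{\Delta h^2}{h^2}\leq\frac43\lambda\tr h^4$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis in which $h=\op{diag}(h_r)$, and set $t_{rs}=\sum_i|(Y_i)_{rs}|^2$.
Then $\ip{\Delta h^j}{h^k}=\sum_{r,s}t_{rs}(h_r^j-h_s^j)(h_r^k-h_s^k)$.
The elementary inequality $(x^2-y^2)^2\leq\frac43(x-y)(x^3-y^3)$ gives $\ip{\Delta h^2}{h^2}\leq\frac43\ip{\Delta h}{h^3}$.
\end{proof}

\section{Proof of the main theorem for orthogonal groups}\label{sec:SO}

Let $G=\SO(n)$ with $n\geq9$, or $G=\Spin(n)$ with $n\geq17$.
We scale so that $g_0(X,Y)=-\frac12\tr XY$.
Let $V$ be the standard representation, $\Lambda^k=\Lambda^kV$, and $S_0^2$ the traceless symmetric square.
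We identify $\Lambda^2$ with $\mathfrak{so}(n)$, with the inner product $g_0$.
We write $U_{21},U_{22},U_{211}$ for the irreducible representations with the indicated highest weights, and $d_{21},d_{22},d_{211}$ for their dimensions.
Thus
\[
d_{21}=\tfrac13n(n^2-4),\qquad d_{22}=\tfrac1{12}n(n+1)(n+2)(n-3),
\]
and there are the standard decompositions
\begin{equation}\label{eq:decomp}
\begin{gathered}
V\otimes\Lambda^2=V\oplus\Lambda^3\oplus U_{21},\qquad \Lambda^2(\Lambda^2)=\Lambda^2\oplus U_{211},\\
S^2(\Lambda^2)=1\oplus S_0^2\oplus\Lambda^4\oplus U_{22}.
\end{gathered}
\end{equation}
All of these representations are real, and in this section we use only real vectors.

\begin{lemma}\label{lem:SO}
The eigenvalues of $g_0$ below $2n$ are $0$, $\lambda_1=n-1$ and $\lambda_2=2n-4$, with multiplicities $1$, $n^2$ and $\binom n2^2$.
If $m(\lambda_1)=n^2$ for the metric $g$, then $U(\lambda_1)=0$ for every irreducible $U\neq V,\Lambda^2$, and $(a,b)=(\dim V(\lambda_1),\dim\Lambda^2(\lambda_1))$ is one of $(n,0)$, $(\frac{n+1}2,1)$, $(1,2)$.
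\end{lemma}

\begin{proof}
The Casimir eigenvalues of $V,\Lambda^2,S_0^2$ are $n-1$, $2n-4$, $2n$.
Every other non-zero highest weight of $\SO(n)$ is the sum of a dominant weight and one of $3\varepsilon_1$, $2\varepsilon_1+\varepsilon_2$, $2\varepsilon_1+2\varepsilon_2$, or $\varepsilon_1+\dots+\varepsilon_k$ with $3\leq k\leq n/2$ (the last sign may be reversed if $k=n/2$).
Their Casimir eigenvalues are $3n+3$, $3n-3$, $4n-4$, $k(n-k)$, all at least $2n$.
Their dimensions are $\binom{n+2}3-n$, $d_{21}$, $d_{22}$, $\binom nk$ (halved if $k=n/2$), all greater than $n^2$.

Now consider an irreducible representation of $\Spin(n)$ that does not descend to $\SO(n)$.
Its Casimir eigenvalue is at least $n(n-1)/8\geq2n$.
The sign changes in the Weyl group act freely on its weights, so its dimension is a multiple of $2^{\lfloor(n-1)/2\rfloor}$.
This power exceeds $n^2$ for $n\geq19$.
For $n=17,18$, a contribution of $256$ to $m(\lambda_1)$ would leave $33$ or $68$.
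These numbers are smaller than $\binom n2$ and not divisible by $n$, so this is impossible.

Hence \eqref{eq:mult} reads $2n^2=2na+n(n-1)b+(n-1)(n+2)c$, where $c=\dim S_0^2(\lambda_1)\leq1$.
Reducing modulo $n$ gives $c=0$, and the list follows.
\end{proof}

Volume is a spectral invariant, so the next statement contains Theorem~\ref{thm:main}(1).

\begin{theorem}\label{thm:SO}
If $\vol(g)\leq\vol(g_0)$ and the spectra of $g$ and $g_0$ agree on $[0,2n)$, counting multiplicities, then $g=g_0$.
\end{theorem}

\begin{proof}
Suppose $g\neq g_0$.
By Theorem~\ref{thm:GSS}, $(a,b)$ is $(\frac{n+1}2,1)$ or $(1,2)$.
If $\xi$ is a unit vector and $\mu_\xi$ has mean at most $2\lambda_1=2n-2$, then
\begin{equation}\label{eq:basic}
2n\,\mu_\xi(0)+(n+1)\,\mu_\xi(\lambda_1)+4\,\mu_\xi(\lambda_2)\geq2,
\end{equation}
because the rest of the mass lies in $[2n,\infty)$.
By \eqref{eq:mean}, this applies to the tensor product of any two unit $\lambda_1$-eigenvectors.

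\emph{Step 1: $\dim U_{21}(\lambda_2)\geq\max(a,b)$.}
Take unit vectors $e\in V(\lambda_1)$ and $v\in\Lambda^2(\lambda_1)$, and put $y=|ve|^2\in[0,1]$.
The components of $e\otimes v$ in $V$ and $\Lambda^3$ have squared norms $y/(n-1)$ and $(1-y)/3$.
They contribute at most $\frac{n+1}{n-1}y+\frac43(1-y)<2$ to \eqref{eq:basic}.
So the projection of $e\otimes v$ to $U_{21}(\lambda_2)$ is non-zero.
This projection is thus a bilinear map that is injective in each variable.

\emph{Step 2: $U_{22}(\lambda_2)\neq0$.}
Put $\tau(v)=\tr v^4$.
The components of $v\otimes v$ in $1$, $S_0^2$ and $\Lambda^4$ have squared norms
\[
\frac2{n(n-1)},\qquad\frac{\tau(v)-4/n}{n-2},\qquad\frac{|v\wedge v|^2}6=\frac{2-\tau(v)}6 .
\]
Since $\mu_{v\otimes v}(\lambda_1)=0$, inequality \eqref{eq:basic} becomes
\begin{equation}\label{eq:vv}
\mu_{v\otimes v}(\lambda_2)\geq\frac{n-3}{2(n-1)}\geq\frac38 .
\end{equation}
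The components in $S_0^2$ and $\Lambda^4$ have total squared norm at most $\frac13$, which proves the claim.

If $b=1$, Steps 1 and 2 give
\[
m(\lambda_2)\geq\tfrac{n+1}2d_{21}+d_{22}=\tfrac1{12}n(n+1)(n+2)(3n-7)>\tbinom n2^2,
\]
a contradiction.
So $b=2$. Let $u,v$ be an orthonormal basis of $\Lambda^2(\lambda_1)$.

\emph{Step 3: $U_{211}(\lambda_2)\neq0$.}
For $\xi=(u\otimes v-v\otimes u)/\sqrt2$, the mean of $\mu_\xi$ is $2\lambda_1-2\sum_i\ip{Y_iu}{v}^2\leq2\lambda_1$.
The component of $\xi$ in $\Lambda^2$ is a multiple of $[u,v]$, with squared norm $|[u,v]|^2/(n-2)\leq2/(n-2)<\frac12$.
It is orthogonal to $u$ and $v$, so $\mu_\xi(\lambda_1)=0$.
By \eqref{eq:basic} we have $\mu_\xi(\lambda_2)\geq\frac12$, and the claim follows.

\emph{Step 4.}
By \eqref{eq:decomp}, $\binom n2^2=n^2+\binom n4+d_{22}+d_{211}$.
The part of $m(\lambda_2)$ not accounted for by Steps 1--3 is therefore
\[
\tbinom n4+n^2-2d_{21}=\tfrac n{24}(n^3-22n^2+35n+58).
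\]
This is negative for $9\leq n\leq20$, so $n\geq21$.
It is also smaller than $\binom n4$ and $d_{22}$.
Hence $\Lambda^4(\lambda_2)=0$, and $U_{22}(\lambda_2)$ is spanned by a single unit vector $w$.

Let $z$ be any unit vector in $\Lambda^2(\lambda_1)$.
The traceless part of $z^2$ lies in $S_0^2$, where $\Delta\geq\lambda_2$.
Lemma~\ref{lem:SV} with $h=\sqrt{-1}\,z$ gives $\lambda_2(\tau(z)-\frac4n)\leq\frac43\lambda_1\tau(z)$, that is,
\[
\tau(z)\leq\frac{12(n-2)}{n(n-4)}\leq\frac23 .
\]
Now \eqref{eq:vv}, applied to $z$, yields $\ip{w}{z\otimes z}^2\geq\frac9{20}-\frac2{57}>\frac{11}{27}$.
In particular $\ip{w}{z\otimes z}$ has constant sign on the unit circle.
So the unit vector $\zeta=(u\otimes u+v\otimes v)/\sqrt2$ satisfies $\ip w\zeta^2>\frac{22}{27}$.

On the other hand, put $t=\tr(uvuv)$, so that $t\leq\tr(u^2v^2)$.
Adding the bounds on $\tau((u\pm v)/\sqrt2)$ gives $\tau(u)+\tau(v)+6t\leq\frac83$.
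Together with $\tau(u)+\tau(v)\leq\frac43$, this gives $\tau(u)+\tau(v)+2t\leq\frac{16}9$.
The component of $\zeta$ in $\Lambda^4$ therefore has squared norm
\[
\tfrac1{12}|u\wedge u+v\wedge v|^2=\tfrac1{12}\big(4-\tau(u)-\tau(v)-2t\big)\geq\tfrac5{27}.
\]
Since $w\perp\Lambda^4$, this contradicts $|\zeta|=1$.
\end{proof}

\section{Proof of the main theorem for special unitary groups}\label{sec:SU}

Let $G=\SU(n)$, $g_0(X,Y)=-\tr XY$ and $V=\C^n$.
We view $V\otimes V=S^2\oplus\Lambda^2$ as the space of matrices with the action $v\mapsto xvx^t$.
We write $|v|$ for the Hilbert--Schmidt norm and $\|v\|$ for the operator norm.

For partitions $\alpha,\beta$, let $U_{\alpha,\beta}$ have highest weight $(\alpha_1,\alpha_2,\dots,-\beta_2,-\beta_1)$.
We abbreviate $U_\alpha=U_{\alpha,\emptyset}$ and $d_\alpha=\dim U_\alpha$.
If $c(\alpha)=\sum_{(i,j)\in\alpha}(j-i)$ is the sum of the contents of $\alpha$, the Casimir eigenvalue of $U_{\alpha,\beta}$ is
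\begin{equation}\label{eq:cas}
(|\alpha|+|\beta|)n+2c(\alpha)+2c(\beta)-(|\alpha|-|\beta|)^2/n .
\end{equation}

For unit vectors $p\in S^2$, $q\in\Lambda^2$, $e\in V$, set $\tau_p=|p^*p|^2$, $\tau_q=|q^*q|^2$ and $\tau_0=|q^*p|^2$.
The sum of all transpositions acts on each copy of $U_\alpha$ in $V^{\otimes|\alpha|}$ as $c(\alpha)$.
Computing its expectation on the following products gives the squared norm of the component in the second summand:
\begin{equation}\label{eq:norms}
\begin{array}{ll}
p\otimes p\in U_4\oplus U_{22}:&\frac23(1-\tau_p),\\[2pt]
q\otimes q\in U_{1111}\oplus U_{22}:&\frac23(1+\tau_q),\\[2pt]
p\otimes q\in U_{31}\oplus U_{211}:&\frac12-\tau_0,\\[2pt]
p\otimes e\in U_3\oplus U_{21}:&\frac23(1-|p\bar e|^2),\\[2pt]
q\otimes e\in U_{111}\oplus U_{21}:&\frac23(1+|q\bar e|^2).
\end{array}
\end{equation}

We first treat $n=3$.

\begin{theorem}\label{thm:SU3}
Let $G=\SU(3)$. If $\vol(g)\leq\vol(g_0)$ and the spectra of $g$ and $g_0$ agree on $[0,6)$, counting multiplicities, then $g=g_0$.
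\end{theorem}

\begin{proof}
The only positive eigenvalue below $6$ is $\lambda_1=\frac83$, with multiplicity $18$.
Conjugate representations contribute equally to \eqref{eq:mult}, so $18=6a+12c+8d$, where $a,c,d$ are the multiplicities of $\lambda_1$ in $V$, $S^2$ and the adjoint representation.
Suppose $g\neq g_0$.
By Theorem~\ref{thm:GSS}, $(a,c,d)=(1,1,0)$.
Let $e\in V$ and $p\in S^2$ be unit $\lambda_1$-eigenvectors.
For $u\in\{e,p\}$, the measure $\mu=\frac12(\mu_{p\otimes u}+\mu_{p\otimes\bar u})$ has mean $\frac{16}3$, so
\[
9\mu(0)+5\mu(\lambda_1)\geq1.
\]

Take $u=e$.
Only the component of $p\otimes\bar e$ in $V$, which is $p\bar e/\sqrt2$, can have mass at $0$ or $\lambda_1$.
Thus $\mu(0)=0$ and $\mu(\lambda_1)\leq\|p\|^2/4$, so $\|p\|^2\geq\frac45$.
Since $|p|=1$, this implies $|\det p|^2\leq\frac45\cdot\frac1{100}=\frac1{125}$.

Take $u=p$, so that $\mu(0)=\frac1{12}$.
Only the component of $p\otimes p$ in $U_{22}\simeq\overline{S^2}$ can have mass at $\lambda_1$.
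By equivariance and \eqref{eq:norms}, this component is $2/\sqrt3$ times the cofactor matrix of $p$.
The inner product of the cofactor matrix with $\bar p$ is $3\det p$, so $\mu(\lambda_1)=6|\det p|^2$.
Hence $|\det p|^2\geq\frac1{120}$, a contradiction.
\end{proof}

For the rest of the section we suppose that, for infinitely many $n$, there is a left-invariant metric $g\neq g_0$ on $\SU(n)$ isospectral to $g_0$.
All limits are taken along these $n$.
We put $N=2n^2$ and $m(S)=\sum_{\nu\in S}m(\nu)$.

\subsection{The bottom of the spectrum}
The \emph{degree} of the highest weight $\sum b_j\omega_j$ is $\sum b_j\min(j,n-j)$, where the $\omega_j$ are the fundamental weights.
For fixed $k$ and large $n$, the irreducible representations of degree $k$ are the $U_{\alpha,\beta}$ with $|\alpha|+|\beta|=k$.
Weyl's formula gives
\[
\dim U_{\alpha,\beta}\sim\frac{f^\alpha f^\beta}{|\alpha|!\,|\beta|!}\,n^k,
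\]
where $f^\alpha$ is the number of standard tableaux of shape $\alpha$.
Let $S_k$ be the set of their Casimir eigenvalues.
By \eqref{eq:cas}, $S_k$ lies within $O(1)$ of $kn$.
The Casimir eigenvalue of $\omega_j$ is at least $j(n-j)$, so by superadditivity all eigenvalues outside $S_0\cup\dots\cup S_k$ are at least $(k+1)(n-k-1)$.

It follows that $m(S_k)\sim N^k/k!$.
Moreover, if $\nu\in S_k$ is drawn with probability $m(\nu)/m(S_k)$, then $\nu-kn$ converges in law to
\[
Z_k=2c(\alpha)+2c(\beta).
\]
Here $|\alpha|=k-|\beta|$ is binomial with parameters $(k,\frac12)$, and given their sizes $\alpha$ and $\beta$ are independent and Plancherel distributed.
Transposing the partitions shows that $\mathbb EZ_k=0$.

We have $S_1=\{\lambda_1\}$ and $S_2=\{\lambda_2,\lambda_3,\lambda_4\}$, where
\[
\lambda_1=n-\tfrac1n,\quad\lambda_2=2n-2-\tfrac4n,\quad\lambda_3=2n,\quad\lambda_4=2n+2-\tfrac4n .
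\]
The first three have multiplicities $N$, $2\binom n2^2$ and $(n^2-1)^2$.

A weight of degree at least $3$ is the sum of a dominant weight and either a weight of degree $3$ or $4$, or some $\omega_j$ with $3\leq j\leq n-3$.
So for large $n$ the corresponding dimension exceeds $N$, and \eqref{eq:mult} reads
\[
2n^2=2na+n(n-1)b+n(n+1)c+(n^2-1)d,
\]
where $a,b,c,d$ are the multiplicities of $\lambda_1$ in $V$, $\Lambda^2$, $S^2$ and the adjoint representation.
Reducing modulo $n$ gives $d=0$.
Theorem~\ref{thm:GSS} excludes $a=n$.
After passing to a subsequence, $(a,b,c)$ is of one fixed type:
\begin{enumerate}
\item[(I)] always $(\frac{n+1}2,1,0)$, or always $(\frac{n-1}2,0,1)$;
\item[(II)] $(1,2,0)$;
\item[(III)] $(0,1,1)$.
\end{enumerate}

Put $E=V(\lambda_1)$, and let $v$ be a unit vector in $\Lambda^2(\lambda_1)$ or $S^2(\lambda_1)$.
Apply Lemma~\ref{lem:SV} to $h=\left(\begin{smallmatrix}0&v\\v^*&0\end{smallmatrix}\right)\in\op{End}(V\oplus\overline V)$.
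Since $\Delta\geq\lambda_2$ on the adjoint representation, we get $\lambda_2(|v^*v|^2-\frac1n)\leq\frac43\lambda_1|v^*v|^2$.
Hence, uniformly in $v$,
\begin{equation}\label{eq:flat}
\|v\|^4\leq|v^*v|^2=O(1/n).
\end{equation}

\subsection{Powers of the reproducing kernel}
Write $\phi_\xi(x)=\ip{x\xi}{\xi}$.
For a finite set $S$ of eigenvalues, let
\[
K_S=\sum_{\nu\in S}\sum_{U\in\widehat G}d_U\sum_u\phi_u,
\]
where $u$ runs over an orthonormal basis of $U(\nu)$.
Schur orthogonality gives $\ip{\phi_\xi}{K_S}=\mu_\xi(S)$ and $\ip{K_S}{K_{S'}}=m(S\cap S')$ in $L^2(G)$.

Put $\phi=K_{S_1}/N$ and $\Phi=\sqrt N\phi$.
The function $\phi$ is real, and it is a convex combination of the $\phi_u$ for unit $\lambda_1$-eigenvectors $u$.
Hence $\phi^k$ is a convex combination of functions $\phi_{u_1\otimes\dots\otimes u_k}$.
Let $\mu_k$ be the same convex combination of the measures $\mu_{u_1\otimes\dots\otimes u_k}$, so that $\mu_k(S)=\ip{\phi^k}{K_S}$.
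The mean of $\mu_k$ is the value of the Laplacian of $\phi^k$ at the identity.
This equals $k\lambda_1$, because $\phi$ attains its maximum $1$ there.

\begin{lemma}\label{lem:gauss}
The moments of $\Phi$ converge to those of a standard real Gaussian.
\end{lemma}

\begin{proof}
Let $P_E$ be the projection onto $E$.
Let $\{v_j\}$ be the union of orthonormal bases of $\Lambda^2(\lambda_1)$ and $S^2(\lambda_1)$; it has one or two elements.
Put $z_0=\tr(P_Ex)$ and $z_j=n\,\phi_{v_j}$.
Then $\Phi=\sqrt2\op{Re}\big(z_0+\sum_{j\geq1}(\frac12+o(1))z_j\big)$, and $\Phi$ has $L^2$-norm one.
So it suffices to show that the joint moments of the $z_j$ converge to those of independent centered complex Gaussians.

Consider a monomial with $r$ factors $z_0$ or $\bar z_0$, and $s$ factors $z_j$ or $\bar z_j$ with $j\geq1$.
For large $n$ its integral vanishes unless it has the same degree $M=\frac r2+s$ in $x$ and in $\bar x$.
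In that case the integrals over $\SU(n)$ and $\op U(n)$ agree.
The Weingarten formula \cite[\S2]{CS} states that
\[
\int\prod_{l=1}^Mx_{i_lj_l}\bar x_{i'_lj'_l}\,dx=\sum_{\sigma,\pi\in\mathfrak S_M}\op{Wg}(\sigma^{-1}\pi)\prod_{l=1}^M\delta_{i_l,i'_{\sigma(l)}}\delta_{j_l,j'_{\pi(l)}},
\]
where $\op{Wg}(\op{id})\sim n^{-M}$ and all other values of $\op{Wg}$ are $O(n^{-M-1})$.
So our integral equals $n^s\sum\op{Wg}(\sigma^{-1}\pi)T(\sigma,\pi)$, where $T(\sigma,\pi)$ is a product of traces of words in $P_E$, $v_j$, $\bar v_j$ and their transposes.

Each contraction joins an index of $V$ to an index of $\overline V$.
Hence each word contains as many letters $v_j$ as letters $\bar v_j$.
A word in $P_E$ alone has length at least two and trace $a\leq n$, so there are at most $r/2$ such words.
Any other word has trace of modulus at most $1$.
By \eqref{eq:flat}, its trace is $o(1)$ if it has more than two letters $v_j,\bar v_j$.

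Thus $T=O(n^{r/2})$, and a term survives in the limit only if $\sigma=\pi$ and all words have length two.
In such a term each $z_0$ is paired with a $\bar z_0$, which gives a factor $a/n$.
Each $z_j$ is paired with some $\bar z_l$ in one of two ways, and each way gives $\delta_{jl}$.
This is Wick's formula.
\end{proof}

Let $H_k$ be the Hermite polynomials, orthonormal for the standard Gaussian and with leading coefficient $1/\sqrt{k!}$.
Put $\kappa_k=K_{S_k}/\sqrt{m(S_k)}$.

\begin{lemma}\label{lem:cluster}
For every fixed $k$:
\begin{enumerate}
\item $H_k(\Phi)-\kappa_k\to0$ in $L^2(G)$;
\item $\mu_k(S)=m(S)/m(S_k)+o(1)$ for $S\subset S_k$;
\item $\int_{\nu\notin S_k}|\nu-k\lambda_1|\,d\mu_k\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cases $k=0,1$ are immediate, and we proceed by induction.
For $j\leq k$ we have
\begin{equation}\label{eq:mass}
\mu_k(S_j)=(1+o(1))\,N^{(j-k)/2}\,\ip{\Phi^k}{\kappa_j}/\sqrt{j!}.
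\end{equation}
By Lemma~\ref{lem:gauss}, $\Phi^k$ is bounded in $L^2$, so \eqref{eq:mass} is $O(n^{-2})$ for $j\leq k-2$.
Also $\ip{\Phi^k}{\kappa_{k-1}}=\ip{\Phi^k}{H_{k-1}(\Phi)}+o(1)=o(1)$, because odd Gaussian moments vanish.
Thus $\mu_k$ has mass $o(1/n)$ below $S_k$, and this part contributes $o(1)$ to the integral in (3).

We have $\int(\nu-k\lambda_1)\,d\mu_k=0$.
The integrand is $O(1)$ on $S_k$ and at least $n-O(1)$ above $S_k$.
So the mass above $S_k$ is $O(1/n)$, and $\mu_k(S_k)\to1$.
By \eqref{eq:mass}, $\ip{\Phi^k}{\kappa_k}\to\sqrt{k!}$.

By induction, $\Phi^k-\sqrt{k!}\,H_k(\Phi)$ is within $o(1)$ of the span of $\kappa_0,\dots,\kappa_{k-1}$.
Hence $\ip{H_k(\Phi)}{\kappa_k}\to1$.
The norm of $H_k(\Phi)$ tends to $1$, so (1) follows.
Pairing $\Phi^k$ with $K_S$ now gives (2).
Finally, (2) implies $\int_{S_k}(\nu-k\lambda_1)\,d\mu_k\to\mathbb EZ_k=0$.
So the integral above $S_k$ also tends to zero, which proves (3).
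\end{proof}

For a unit vector $u$, put $\delta(u)=\sum_i|\ip{Y_iu}{u}|^2$.

\begin{lemma}\label{lem:delta}
We have $\delta(v)\to0$ uniformly for unit vectors $v$ in $\Lambda^2(\lambda_1)$ or $S^2(\lambda_1)$, and $\delta(e)=O(1)$ uniformly for unit vectors $e\in E$.
\end{lemma}

\begin{proof}
The mean of $\mu_{e\otimes\bar e}$ is $2\lambda_1-2\delta(e)$.
It is at least $(1-\frac1n)\lambda_2$, since $\Delta\geq\lambda_2$ on the adjoint representation.
This proves the second assertion.

Choose $v$ maximizing $\delta$, and include it in the basis that defines $\phi$.
The coefficient of $\phi_v$ in $\phi$ is at least $\frac15$, so $\mu_k\geq5^{-k}\mu_{v^{\otimes k}}$.
The mean of $\mu_{v^{\otimes k}}$ is $k\lambda_1+k(k-1)\delta(v)$.
For $\epsilon>0$, Jensen's inequality and Lemma~\ref{lem:cluster} give
\begin{align*}
k(k-1)\delta(v)-\epsilon k^2&\leq5^k\int(\nu-k\lambda_1-\epsilon k^2)_+\,d\mu_k\\
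&=5^k\,\mathbb E(Z_k-\epsilon k^2)_++o(1).
\end{align*}
Now $Z_k\leq k\max(\alpha_1,\beta_1)\leq k^2$.
By Schensted's theorem \cite{Schensted}, the first row of a Plancherel partition of $s$ has the law of the length of a longest increasing subsequence of a random permutation of $s$ letters.
It is therefore at least $l$ with probability at most $\binom sl/l!\leq2^s/l!$.
Consequently
\[
\limsup_{n\to\infty}\delta(v)\leq\frac k{k-1}\Big(\epsilon+\frac{2\cdot10^k}{\lceil\epsilon k\rceil!}\Big).
\]
Let $k\to\infty$, and then $\epsilon\to0$.
\end{proof}

\subsection{Types (I) and (II)}
Table~\ref{table} lists subspaces $F$ of tensor products of first eigenspaces.
Each comes with an irreducible summand $U$ of the ambient tensor product.
In type (I), $v$ is the unit eigenvector in $U_\alpha$, where $\alpha=(1,1)$ or $(2)$.
In type (II), $E'=\Lambda^2(\lambda_1)$.
In type (III), $u\in U_\alpha$ and $v\in U_\beta$ are the unit eigenvectors, for each of the four choices of $\alpha,\beta\in\{(1,1),(2)\}$.

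\begin{table}[ht]
\caption{The pairs $(F,U)$.}\label{table}
$\begin{array}{cccc}
\text{type}&F&U&\text{limiting mass}\\\hline
\text{(I)}&\C\,v\otimes\bar v&U_{\alpha,\alpha}&1/8\\
\text{(I)}&v\otimes\overline E&U_{\alpha,1}&1/4\\
\text{(I)}&v\otimes E&U_{21}&1/6\\
\text{(II)}&E'\otimes\overline{E'}&U_{11,11}&1/2\\
\text{(II)}&\Lambda^2E'&U_{211}&1/8\\
\text{(III)}&\C\,u\otimes\bar v&U_{\alpha,\beta}&\text{positive}
\end{array}$
\end{table}

Let $r=\dim F$, and let $\iota\colon F\to U$ be the orthogonal projection.
Each pair has the following properties.
\begin{enumerate}
\item[(a)] The expansion of $\phi^2$ contains $\theta\sum_j\phi_{\xi_j}$, where $\{\xi_j\}$ is an orthonormal basis of $F$ and $\theta r$ has a positive limit. The remaining terms have no component in $U$. Also $d_Ur/N^2$ has a positive limit.
\item[(b)] Uniformly for unit $\xi\in F$, $|\iota\xi|^2$ tends to $\frac23$ if $U=U_{21}$, and to $1$ otherwise.
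\item[(c)] Uniformly for unit $\xi\in F$, the mean of $\mu_\xi$ is $2\lambda_1+o(1)$.
\end{enumerate}
Property (a) is read off from the definition of $\phi$.
Property (c) follows from Lemma~\ref{lem:delta} and the Cauchy--Schwarz inequality in \eqref{eq:mean}, after polarizing $\delta$ in type (II).
For (b), the case $U_{21}$ follows from \eqref{eq:norms} and \eqref{eq:flat}, and $\Lambda^2E'\subset\Lambda^2(\Lambda^2)=U_{211}$.
In the remaining cases $U$ is the kernel of the contraction $C$ of one index with one conjugate index.
Here $|C\xi|\leq2$, while the non-zero eigenvalues of $CC^*$ are at least $(n-2)/4$, so $1-|\iota\xi|^2=O(1/n)$.

The last column of the table is the limit of the mass of the part of $\mu_2$ that comes from $U$ and $\overline U$.
It follows from (b) and from the limiting shares of the eigenspaces in $\phi$.
These are $\frac14$ for each of $v,\bar v,E,\overline E$ in type (I), and $\frac12$ for each of $E',\overline{E'}$ in type (II).

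\begin{lemma}\label{lem:middle}
For each pair in Table~\ref{table}, the part of $\mu_2$ that comes from $U$ has mass $o(1)$ outside $\lambda_3$.
\end{lemma}

\begin{proof}
Let $P$ be the projection of $U$ onto $\bigoplus_{\nu\in S_2}U(\nu)$, and let $\Pi$ be the projection onto $\iota F$.
The function $x\mapsto\tr_U(xT)$ has squared $L^2$-norm $|T|^2/d_U$.
Take the $U$-isotypic part of Lemma~\ref{lem:cluster}(1) with $k=2$.
By (a), we obtain an operator $A$ with range in $\iota F$ such that $|A-P|^2=o(N^2/d_U)=o(r)$.
Hence
\begin{equation}\label{eq:align}
|(1-\Pi)P|^2=o(r).
\end{equation}

Let $\nu\in\{\lambda_2,\lambda_4\}$.
We claim that $\dim U(\nu)=o(r)$.
Otherwise $\dim U(\nu)\geq\epsilon r$ along a subsequence.
Take an orthonormal basis $\{w_j\}$ of $U(\nu)$, and put $\eta_j=\iota^*w_j\in F$.
By (b) and \eqref{eq:align}, $|\eta_j|^2\geq\frac23-o(1)$ for all but $o(r)$ indices $j$.

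On the ambient tensor product, let $R$ act as $|\nu'-2\lambda_1|$ on the $\nu'$-eigenspace if $\nu'\notin S_2$, and as zero if $\nu'\in S_2$.
Since $\iota$ is a contraction, (a) and Lemma~\ref{lem:cluster}(3) give
\[
\sum_j\ip{R\eta_j}{\eta_j}\leq\sum_j\ip{R\xi_j}{\xi_j}=o(r).
\]
So there is an index $j$ with both $|\eta_j|^2\geq\frac23-o(1)$ and $\ip{R\eta_j}{\eta_j}=o(1)$.
The unit vector $\xi=\eta_j/|\eta_j|$ satisfies $\mu_\xi(\nu)\geq|\ip\xi{w_j}|^2=|\eta_j|^2$.
The points of $S_2$ lie at $2\lambda_1-2$, $2\lambda_1$, $2\lambda_1+2$, up to $o(1)$.
Hence the mean of $\mu_\xi$ differs from $2\lambda_1$ by at least $2(\frac23-\frac13)-o(1)$.
This contradicts (c) and proves the claim.

The mass that $U$ contributes at $\nu$ is at most $\theta\dim U(\nu)=o(1)$.
The mass outside $S_2$ is $o(1)$ by Lemma~\ref{lem:cluster}(2).
\end{proof}

By Lemma~\ref{lem:middle} and the table, $\liminf\mu_2(\lambda_3)$ is at least $\frac{13}{24}$ in type (I) and at least $\frac58$ in type (II).
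But Lemma~\ref{lem:cluster}(2) gives $\mu_2(\lambda_3)\to\frac12$.
So these two types do not occur.

\subsection{Type (III)}
Let $p\in S^2$ and $q\in\Lambda^2$ be the unit $\lambda_1$-eigenvectors.
For $u,v\in\{p,q\}$, put $\gamma_{uv}=\mu_{u\otimes v}(\lambda_2)$.
By \eqref{eq:flat}, the numbers $\tau_p,\tau_q,\tau_0$ tend to zero.

\emph{Step 1: the location of $\lambda_2$ and $\lambda_3$.}
By Lemma~\ref{lem:middle}, $\lambda_3$ occurs in each of the four representations $U_{\alpha,\beta}$ of the table.
Each has dimension $\sim n^4/4$, and $m(\lambda_3)\sim n^4$.
So for large $n$, $\lambda_3$ occurs in no other representation of degree $4$, and in particular $\mu_{u\otimes v}(\lambda_3)=0$.
The mean of $\mu_{u\otimes v}$ is $2\lambda_1+o(1)$ by Lemma~\ref{lem:delta}.
As $\mu_{u\otimes v}\leq25\mu_2$, Lemma~\ref{lem:cluster}(3) yields $\gamma_{uv}\to\frac12$.

By \eqref{eq:norms}, it follows that $\lambda_2$ occurs in $U_{22}$, and in at least one of $U_{31}$, $U_{211}$.
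Now
\begin{equation}\label{eq:fill}
\tfrac12m(\lambda_2)=d_{1111}+d_{22}+d_{211},
\end{equation}
while $d_{22}>d_{1111}$, $d_4>d_{1111}$ and $d_{31}>d_{211}$.
Hence $U_{22}(\lambda_2)$ is spanned by one unit vector $w$.

Let $\hat p,\hat q\in U_{22}$ be the components of $p\otimes p$ and $q\otimes q$.
By Schur--Weyl duality, the two copies of $U_{22}$ in $V^{\otimes4}$ are identified isometrically by an element of $\C[\mathfrak S_4]$ that does not depend on $n$.
The complete contractions of $p\otimes p$ with $\bar q\otimes\bar q$ are $0$ and $\pm\tr(pq^*pq^*)$.
Therefore
\begin{equation}\label{eq:orth}
|\ip{\hat p}{\hat q}|\leq\text{const}\cdot\tau_0 .
\end{equation}
Suppose $\lambda_2$ occurred in neither $U_4$ nor $U_{1111}$.
Then the squared inner products of $w$ with the asymptotically orthogonal unit vectors $\hat p/|\hat p|$ and $\hat q/|\hat q|$ would both tend to $\frac34$, which is impossible.
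Comparing with \eqref{eq:fill}, we conclude that $\lambda_2$ occurs exactly once in each of $U_{1111},U_{22},U_{211}$ and their conjugates, and nowhere else.

\emph{Step 2: exact inequalities.}
From now on $n$ is large and fixed.
By Step 1, $\mu_{u\otimes v}$ is supported on $\{\lambda_2\}\cup[\lambda_4,\infty)$, and $\mu_{u\otimes\bar v}$ is supported on $\{0\}\cup[\lambda_3,\infty)$.
Their means add up to $4\lambda_1$, so
\[
\gamma_{uv}\geq\tfrac12-\tfrac n2\,\mu_{u\otimes\bar v}(0).
\]
If equality holds, then $\mu_{u\otimes\bar v}$ is supported on $\{0,\lambda_3\}$.
Explicitly,
\begin{equation}\label{eq:gamma}
\gamma_{pq}\geq\frac12,\qquad\gamma_{pp}\geq\frac{n-1}{2(n+1)},\qquad1-\gamma_{qq}\leq\frac{n+1}{2(n-1)} .
\end{equation}

Since $U_{31}(\lambda_2)=0$, \eqref{eq:norms} gives $\gamma_{pq}\leq\frac12-\tau_0$.
So $\tau_0=0$, which means that $p$ and $q$ have orthogonal ranges.
Their ranks $k$ and $l$ satisfy $k+l\leq n$, $\tau_p\geq1/k$ and $\tau_q\geq1/l$.
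By \eqref{eq:orth}, $\hat p\perp\hat q$.

We have $|\ip w{\hat p}|^2=\gamma_{pp}$ and $|\ip w{\hat q}|^2\geq\gamma_{qq}-(1-|\hat q|^2)$.
Bessel's inequality then gives $\gamma_{pp}/|\hat p|^2\leq(1-\gamma_{qq})/|\hat q|^2$.
Using \eqref{eq:norms}, \eqref{eq:gamma} and the fact that $\log(1-1/x)$ is increasing and concave for $x>1$, we get
\begin{align*}
\gamma_{pp}&\leq\frac{n+1}{2(n-1)}\Big(1-\frac1k\Big)\Big(1-\frac1{l+1}\Big)\\
&\leq\frac{n+1}{2(n-1)}\Big(1-\frac2{n+1}\Big)^2=\frac{n-1}{2(n+1)} .
\end{align*}
Thus equality holds in the second inequality of \eqref{eq:gamma}, and $\mu_{p\otimes\bar p}$ is supported on $\{0,\lambda_3\}$.

\emph{Step 3.}
View $p\otimes\bar p$ as the projection $\Pi_p\in\op{End}(S^2)$ onto $\C p$.
We have just shown that $\Delta\Pi_p=\lambda_3(\Pi_p-\op{Id}/d_2)$, where $d_2=\dim S^2$.
Choose a unit vector $f$ in the range of $q$, and put $\xi=f\otimes f$.
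Since $f$ is orthogonal to the range of $p$, the vector $\xi$ is orthogonal to $p$ and to $Y_i\cdot p=Y_ip+pY_i^t$ for every $i$.
Therefore
\[
-\frac{\lambda_3}{d_2}=\ip{(\Delta\Pi_p)\xi}{\xi}=-2\sum_i|\ip{Y_i\cdot p}{\xi}|^2=0,
\]
which is absurd.
This excludes type (III) and completes the proof of Theorem~\ref{thm:main}.\qed

\begin{remark}
We have not computed a value for $n_0$.
The proof also leaves Question~\ref{question} open for the exceptional groups, for the orthogonal and spin groups of small rank not covered by Theorem~\ref{thm:main} or by earlier work, and for the quotients of the classical groups on which the standard representation is not defined.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BLP} R.~G.~Bettiol, E.~A.~Lauret, P.~Piccione, \emph{The first eigenvalue of a homogeneous CROSS}, J. Geom. Anal. \textbf{32} (2022), 76.

\bibitem{BH} J.~Bonifacio, K.~Hinterbichler, \emph{Bootstrap bounds on closed Einstein manifolds}, arXiv:2007.10337.

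\bibitem{CS} B.~Collins, P.~\'Sniady, \emph{Integration with respect to the Haar measure on unitary, orthogonal and symplectic group}, Comm. Math. Phys. \textbf{264} (2006), 773--795.

\bibitem{GSS} C.~S.~Gordon, D.~Schueth, C.~J.~Sutton, \emph{Spectral isolation of bi-invariant metrics on compact Lie groups}, Ann. Inst. Fourier \textbf{60} (2010), 1617--1628.

\bibitem{Lauret3} E.~A.~Lauret, \emph{The smallest Laplace eigenvalue of homogeneous 3-spheres}, Bull. Lond. Math. Soc. \textbf{51} (2019); arXiv:1801.04259.

\bibitem{LauretSp} E.~A.~Lauret, \emph{Spectral uniqueness of bi-invariant metrics on symplectic groups}, Transform. Groups \textbf{24} (2019); arXiv:1706.09012.

\bibitem{LR} E.~A.~Lauret, J.~S.~Rodr\'iguez, \emph{Spectrally distinguishing symmetric spaces I, II}, arXiv:2311.09719, arXiv:2411.06886.

\bibitem{LSS} S.~Lin, B.~Schmidt, C.~Sutton, \emph{Geometric structures and the Laplace spectrum, part II}, Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:1910.14118.

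\bibitem{Proctor} E.~Proctor, \emph{Isospectral metrics and potentials on classical compact simple Lie groups}, Michigan Math. J. \textbf{53} (2005); arXiv:math/0408152.

\bibitem{Schensted} C.~Schensted, \emph{Longest increasing and decreasing subsequences}, Canad. J. Math. \textbf{13} (1961), 179--191.

\bibitem{Schueth} D.~Schueth, \emph{Isospectral manifolds with different local geometries}, J. Reine Angew. Math. \textbf{534} (2001), 41--94.

\bibitem{Tanno} S.~Tanno, \emph{Eigenvalues of the Laplacian of Riemannian manifolds}, T\^ohoku Math. J. \textbf{25} (1973), 391--403.

\end{thebibliography}

\end{document}
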